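# Dimensions of all irreducible representations of semisimple Lie algebras in characteristic p > h

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula for the dimension of every irreducible representation of a semisimple Lie algebra, for every $p$-character and every prime $p$ larger than the Coxeter number. Its input is the stalks of modular intersection cohomology sheaves on the affine flag variety. For large $p$ it involves only Kazhdan–Lusztig polynomials, left cells and Duflo involutions. For $\mathfrak{sl}_n$ we also obtain all torus characters.

## 1. Introduction

Let $G$ be a simple, simply connected group over $\Bbbk=\overline{\mathbb F}_p$, with Lie algebra $\mathfrak g$ and enveloping algebra $U$. Assume throughout that $p$ exceeds the Coxeter number $h$. Every simple $U$-module factors through a reduced enveloping algebra $U_\chi$. The basic problem is to find the dimensions of these modules. By theorems of Kac–Weisfeiler and Friedlander–Parshall, it suffices to treat simple $\mathfrak g$ and nilpotent $\chi$; see [Ja2]. The categorification of Nandakumar and Zhao [NZ] belongs to a programme aimed at this problem for $\mathfrak{sl}_n$.

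### Previous results

* For $\chi=0$, Lusztig's character formula holds for $p\gg0$ [AJS] and fails for many $p>h$ [Wi]. It has replacements in terms of modular sheaves [RW, BR].
* For arbitrary $\chi$ and $p>h$, the number of simple modules is known [BMR]. Their dimensions are known in special cases, such as subregular $\chi$ [Ja2].
* For $p\gg0$, Bezrukavnikov and Mirković [BM] identified the simple modules with Lusztig's canonical basis. This description does not give dimension formulas in general.
* For $p\gg0$, Bezrukavnikov and Losev [BL] computed the dimensions and characters of *equivariantly* irreducible modules. These are direct sums of simple modules, and [BL, §1.3] leaves their explicit decomposition open.

We remove both restrictions from the dimension problem: we treat all $p>h$, and we treat the simple modules themselves. We start from an equivalence of Losev [Lo] and Bezrukavnikov–Riche [BR]. The latter authors expressed the expectation that it would allow results on Lie algebras to be extended beyond large characteristic.

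### Notation

Let $T$ be a maximal torus, with character lattice $X$, roots $\Phi$, Weyl group $W$ and half-sum of positive roots $\rho$. Fix a $W$-invariant Euclidean norm on $X_{\mathbb R}$.

The group $\widetilde W=W\ltimes X$ acts on $X$, with translations $t_\nu(\mu)=\mu+p\nu$. Its simple reflections are the reflections in the walls of
$$D=\{\mu\in X: 0\le\langle\mu,\alpha^\vee\rangle\le p\ \text{ for all }\alpha>0\}.$$
Let $\Omega$ be its subgroup of length-zero elements, and put $\mathbb H=\mathbb C\widetilde W$. "Central character $\mu$" means the Harish-Chandra character of highest weight $\mu-\rho$.

**Modules.** For a nilpotent orbit $\mathbb O=G\chi$, let $C$ be the reduced stabilizer of $\chi$ and $A=C/C^\circ$. Let $\mathcal B_\chi$ be the Springer fibre and $a_{\mathbb O}=\dim\mathcal B_\chi$.

Let $Y_\chi$ be the $A$-set of simple $U_\chi$-modules with central character $\rho$. For $L\in Y_\chi$ and $\mu\in D$, let $L^\mu=T_\rho^\mu L$ be the translate of $L$. The nonzero $L^\mu$ are exactly the simple $U_\chi$-modules with central character $\mu$ ([Ja2, §H]; see also [BMR, §6]). So it suffices to find all $\dim L^\mu$.

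**Orbit data.** Write the Springer correspondence as
$$H^{2a_{\mathbb O}}(\mathcal B_\chi)=\bigoplus_{\phi\in\operatorname{Irr}A}E_{\mathbb O,\phi}\otimes\phi,$$
normalized so that $H^0$ is trivial. Let $\gamma$ be the dominant cocharacter given by the weighted Dynkin diagram of $\mathbb O$. Put
$$\Psi=\{\alpha>0:\langle\alpha,\gamma\rangle\le1\},\qquad 
\kappa_{\mathbb O}=\sum_{S\subseteq\Psi}(-1)^{|S|}\Big\|\sum_{\alpha\in S}\alpha\Big\|^{2a_{\mathbb O}},$$
with the convention $0^0=1$.

**Cells.** Let $\mathsf P$ be the category of Iwahori-constructible perverse $\Bbbk$-sheaves on the affine flag variety of the dual group. In the two cases $(E_7,p=19)$ and $(E_8,p=31)$, which [BR] excludes, let $\mathsf P$ be its Soergel-bimodule model from [Lo].

The standard objects $\Delta_w$ and simple objects $IC_w$ are indexed by $\widetilde W$. Write
$$[IC_w]=\sum_y m_{y,w}[\Delta_y],\qquad c_w=\sum_y m_{y,w}\,y\in\mathbb H.$$
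Up to sign, the $m_{y,w}$ are Euler characteristics of stalks.

Let $\le_L$ be the preorder generated by: $y\le_Lw$ if $c_y$ occurs in $xc_w$ for some $x\in\widetilde W$. Its equivalence classes are the *left $\Bbbk$-cells*, and right $\Bbbk$-cells are defined likewise. A left $\Bbbk$-cell $\Gamma$ has the usual cell module $M_\Gamma$. Its space of $X$-coinvariants $(M_\Gamma)_X$ is a finite-dimensional $W$-module.

For $c=\sum m_y\,y\in\mathbb H$ put
$$N_k(c;\mu,\mu')=\sum_y m_y\,\|\mu-y\mu'\|^{2k},\qquad a(w)=\min\{k:N_k(c_w;\rho,\rho)\ne0\}.$$
We will see that the minimum exists. Call $w$ *distinguished* if $\operatorname{Ext}^{a(w)}(IC_e,IC_w)\neq0$. Geometrically, this says that the stalk of $IC_w$ at the base point is nonzero in degree $-a(w)$.

### Results

**Theorem A.** *Let $p>h$. There is a bijection $\Gamma\mapsto(\mathbb O,Y_\Gamma)$ from left $\Bbbk$-cells to pairs consisting of a nilpotent orbit $\mathbb O=G\chi$ and an $A$-orbit $Y_\Gamma\subseteq Y_\chi$, with the following properties.*

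1. *We have $(M_\Gamma)_X\cong\bigoplus_\phi E_{\mathbb O,\phi}^{\oplus[\mathbb CY_\Gamma:\phi]}$. The cell module therefore determines $\mathbb O$, and it determines the orbit size:*
$$n_\Gamma:=|Y_\Gamma|=\sum_{\phi:\,E_{\mathbb O,\phi}\ne0}\dim\phi\cdot[(M_\Gamma)_X:E_{\mathbb O,\phi}].$$
2. *The cell $\Gamma$ contains exactly one distinguished element $d$. We have $a(d)=a_{\mathbb O}=:a$ and $\kappa_{\mathbb O}\ne0$. For all $L\in Y_\Gamma$ and $\mu\in D$,*
$$\boxed{\;(\dim L^\mu)^2=\frac{(-1)^a\,p^{\dim\mathbb O}}{n_\Gamma\,\kappa_{\mathbb O}}\sum_{y\le d}m_{y,d}\,\|\mu-y\mu\|^{2a}.\;}$$

**Theorem B.** *If $p$ exceeds a bound depending only on $\Phi$, the distinguished elements are exactly the Duflo involutions of $\widetilde W$. For each of them, $m_{y,d}=(-1)^{\ell(d)-\ell(y)}P_{y,d}(1)$, and $(M_\Gamma)_X$ is the space of coinvariants of the Kazhdan–Lusztig left cell module of $d$.*

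To my knowledge the resulting dimension formula is new even for $p\gg0$. Theorem C in §9 gives the characters for $\mathfrak{sl}_n$.

**Example.** Take the minimal orbit of $\mathfrak{sp}_4$. Then $a=2$, $\Psi=\{e_1\pm e_2,2e_2\}$ and $\kappa_{\mathbb O}=32$. Also $n_\Gamma=1$, because the centre of $G$ surjects onto $A$. For the two commuting simple reflections, $d=s_0s_1$ is distinguished and $c_d=(s_0-1)(s_1-1)$. The formula gives
$$\dim L^\mu=\tfrac12p^2(\mu_1-\mu_2)(p-\mu_1-\mu_2).$$

**Credit and scope.** A correspondence between $A$-orbits and left cells was predicted by Lusztig and by Humphreys [Hu], and is known for $p\gg0$ (see [BM, BL]). Part 1 is an affine analogue of a theorem of Losev and Ostrik on finite W-algebras [LO]. Its proof is related to Kato's standard modules [Ka]. Part 2 is modelled on Joseph's Goldie rank polynomials. We do not treat $p\le h$, and we neither use nor prove that $\Bbbk$-cells equal Kazhdan–Lusztig cells.

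## 2. Results used

All Grothendieck groups are complexified. We suppress Frobenius twists in the notation for orbits.

### Harish-Chandra bimodules

A *Harish-Chandra bimodule* is a finitely generated $U$-bimodule with a compatible rational $G$-action whose differential is the adjoint action. The left and right actions of the $p$-centre $Z_p$ agree, so it is a coherent sheaf on $\mathfrak g^{*(1)}$. If it has integral generalized central characters, it is supported on the nilpotent cone $\mathcal N$. Translation functors act on both sides and are $Z_p$-linear.

Let $\mathsf{HC}$ be the category of such bimodules with generalized central character $\rho$ on both sides. Let $\mathsf{HC}'$ be the subcategory on which the right central character is strict. The two have the same Grothendieck group. Let $\bar U\in\mathsf{HC}'$ be the quotient of $U$ by the central character $\rho$.

Write $\Theta_s$ for the left wall-crossing functors, and $\Theta_\omega=T_\rho^{\omega^{-1}\rho}$ for $\omega\in\Omega$.

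**Theorem 2.1** ([Lo, Theorems 1.1 and 1.5]; [BR] for the constructible version). *There is an equivalence $D^b\mathsf P\cong D^b\mathsf{HC}'$ with the following properties.*

* *The Bott–Samelson tilting object of class $\omega(1+s_1)\cdots(1+s_k)$ goes to $\Theta_\omega\Theta_{s_1}\cdots\Theta_{s_k}\bar U$.*
* *The category $\mathsf P$ goes onto the heart of the perverse coherent t-structure with perversity $\mathbb O\mapsto a_{\mathbb O}=\frac12\operatorname{codim}_{\mathcal N}\mathbb O$.*

For a smooth subgroup $H\subseteq C$, let $\mathsf{Bim}(H)$ be the category of finite-dimensional $U_\chi$-bimodules with generalized central characters $\rho$ and a compatible $H$-action integrating the adjoint action of $\operatorname{Lie}H$. The scheme-theoretic stabilizer of $\chi$ is $G_1C$, where $G_1$ is the Frobenius kernel. Hence taking the fibre at $\chi$ identifies sheaves of Harish-Chandra bimodules on $\mathbb O$ with $\mathsf{Bim}(C)$.

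Let $\mathcal L_w$ be the image of $IC_w$. Simple perverse coherent objects are intermediate extensions ([AB, §4], [BM, §6.2]). This means:

**(P)** The support of $\mathcal L_w$ is the closure of one orbit $\mathbb O_w$. On that orbit, $\mathcal L_w$ is a simple object $S_w\in\mathsf{Bim}(C)$ placed in degree $a_{\mathbb O_w}$. Its local cohomology along any boundary orbit $\mathbb O'$ vanishes in degrees $\le a_{\mathbb O'}$. The map $w\mapsto(\mathbb O_w,S_w)$ is a bijection onto all such pairs.

### Springer theory

**(S1)** If finite simple reflections act by $\Theta_s-1$, then $\mathbb CY_\chi\cong H^*(\mathcal B_\chi)$ as $W\times A$-modules ([BMR, §§5.4 and 7], [Ri], [BM, §1]).

**(S2)** The module $E_{\mathbb O,\phi}$ occurs in $H^*(\mathcal B_{\chi'})$ only if $\chi'\in\overline{\mathbb O}$. For $\chi'\in\mathbb O$ it occurs only in top degree.

**(S3)** If $\phi$ occurs in $H^*(\mathcal B_\chi)$, then $E_{\mathbb O,\phi}\neq0$.

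**(S4)** The smallest $k$ such that $E_{\mathbb O,1}$ occurs in $S^k(X_{\mathbb C})$ is $a_{\mathbb O}$.

Facts (S2) and (S4) are due to Borho–MacPherson. Fact (S3) is due to Shoji, Beynon–Spaltenstein and Lusztig. See [Sh] and [Lu2, §24].

## 3. The Grothendieck group

Let $B$ be the Borel subgroup with negative roots, and $\mathcal D$ the sheaf of crystalline differential operators on $G/B$. For $\mu,\mu'\in X$ put
$$P(\mu,\mu')=\sum_i(-1)^i\big[H^i\big(G/B,\ \mathcal O(\mu-\rho)\otimes\mathcal D\otimes\mathcal O(\rho-\mu')\big)\big].$$
This is a virtual Harish-Chandra bimodule with central characters $\mu,\mu'$. By [BMR, Proposition 3.4.1], $P(\rho,\rho)=[\bar U]$.

Let $V$ be a $G$-module. Filtering $V\otimes\mathcal O$ by equivariant subbundles gives
$$V\otimes P(\mu,\mu')=\sum_\nu\dim V_\nu\cdot P(\mu+\nu,\mu').\tag{3.1}$$
The usual weight argument [Ja1, II.7.7] now gives, for $\lambda,\mu\in D$ and $x\in\widetilde W$,
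$$T_\lambda^\mu P(x\lambda,\mu')=\sum_{\nu\in\operatorname{Stab}(\lambda)\mu}P(x\nu,\mu').\tag{3.2}$$
Here we use $p\nmid[X:\mathbb Z\Phi]$, which also implies that $\rho$ has trivial stabilizer in $\widetilde W$. The same formulas hold in the second variable when we tensor with $V^*$ on the right.

Let $\mathcal F$ be a finitely generated $(\mathbb Z\times X)$-graded $S(\mathfrak g)$-module supported on $\mathcal N$. Let $H_{\mathcal F}$ be its Hilbert series, with $q$ recording the $\mathbb Z$-degree. Put
$$\sigma_q(\mathcal F)=H_{\mathcal F}\prod_{\alpha\in\Phi}(1-qe^\alpha)=\sum_i(-1)^i\operatorname{ch}\operatorname{Tor}^{S(\mathfrak g)}_i(\mathcal F,\Bbbk[\mathfrak t^*]).$$
This is a Laurent polynomial, because $\mathcal N\cap\mathfrak t^*=\{0\}$. Let $\sigma(\mathcal F)$ be its value at $q=1$.

For a bimodule $M$ put $\sigma(M)=\sigma(\operatorname{gr}M)$, using a $G$-stable good filtration. As usual, this is independent of the filtration and additive in $M$.

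The order filtration on $\mathcal D$ shows that $\operatorname{gr}P(\mu,\mu')$ has the class of $R\Gamma(T^*(G/B),\mathcal O(\mu-\mu'))$. By Weyl's formula, $R\Gamma(T^*(G/B),\mathcal O(\nu))$ has Hilbert series
$$\sum_{u\in W}u\Big(\frac{e^\nu}{\prod_{\alpha>0}(1-e^{-\alpha})(1-qe^{\alpha})}\Big).$$
Writing $\Sigma(\nu)=\sum_{u\in W}e^{u\nu}$, we obtain
$$\sigma\big(R\Gamma(T^*(G/B),\mathcal O(\nu))\big)=\Sigma(\nu),\qquad \sigma(P(\mu,\mu'))=\Sigma(\mu-\mu').\tag{3.3}$$

Use Theorem 2.1 to identify $K(\mathsf{HC})$ with $\mathbb H$, so that $[\mathcal L_w]=c_w$.

**Lemma 3.1.** *For $x,y\in\widetilde W$ we have $P(x\rho,y\rho)=x^{-1}y$.*

*Proof.* By (3.2), the map $x\mapsto P(x^{-1}\rho,\rho)$ intertwines left multiplication by $1+s$ and $\omega$ with $\Theta_s$ and $\Theta_\omega$. It therefore agrees with our identification on Bott–Samelson classes, which span $\mathbb H$. This proves the case $y=e$.

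By (3.2), for any $v\in\widetilde W$ we now have $v\cdot P(x\rho,y\rho)=P(xv^{-1}\rho,y\rho)$. Hence
$$\sigma\big(v\cdot P(x\rho,y\rho)\big)=\Sigma(v^{-1}\rho-x^{-1}y\rho)=\sigma(v\cdot x^{-1}y).$$
Finally, an element $c=\sum m_zz$ is determined by the values $\sigma(vc)=\sum m_z\Sigma(v^{-1}\rho-z\rho)$: take $v^{-1}\rho$ sufficiently dominant. ∎

Together with (3.1) and (3.2), the lemma has four consequences.

* **(K1)** Wall-crossing functors and $\Omega$-translations, on either side, act by multiplication on that side by the elements $1+s$ and $\omega$.
* **(K2)** Tensoring with a $G$-module on one side and projecting to $\mathsf{HC}$ is multiplication on that side by an element of $\mathbb H$.
* **(K3)** Tensoring with a Frobenius twist $V^{(1)}$ is multiplication by $\sum_\nu\dim V_\nu\,t_{-\nu}$. These elements span the central subalgebra $\mathsf Z=\mathbb C[X]^W$.
* **(K4)** Write $M^{\mu,\mu'}$ for the translate of $M$ on both sides to $\mu,\mu'\in D$. Then $y^{\mu,\mu'}=P(\mu,y\mu')$.

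For a closed $G$-stable subset $Z\subseteq\mathcal N$, let $\mathbb H_Z$ be the span of the $c_w$ with $\mathbb O_w\subseteq Z$. By (P), dévissage and induction on $Z$, the corresponding $[\mathcal L_w]$ span the Grothendieck group of bimodules supported on $Z$. They are linearly independent in $\mathbb H$, so that group is $\mathbb H_Z$. By (K1), it is a two-sided ideal.

Put $J_{\mathbb O}=\mathbb H_{\overline{\mathbb O}}/\mathbb H_{\partial\mathbb O}$. Restriction to $\mathbb O$ and dévissage give an isomorphism
$$\operatorname{gen}:J_{\mathbb O}\xrightarrow{\ \sim\ }K(\mathsf{Bim}(C)),\qquad c_w\mapsto(-1)^{a_{\mathbb O}}[S_w].$$
The same construction applies to other central characters and commutes with translation functors.

## 4. Dimensions of generic fibres

Let $I\subset\mathbb C[X]$ be the augmentation ideal. The functional $\tau_k(e^\nu)=\|\nu\|^{2k}/|W|$ kills $I^{2k+1}$, since $\|\nu\|^{2k}$ is a polynomial of degree $2k$. By (3.3) and (K4),
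$$N_k(c;\mu,\mu')=\tau_k\big(\sigma(c^{\mu,\mu'})\big).$$

**Proposition 4.1.** *Let $c\in\mathbb H_{\overline{\mathbb O}}$, $a=a_{\mathbb O}$ and $\mu,\mu'\in D$. Then $\sigma(c^{\mu,\mu'})\in I^{2a}$, so $N_k(c;\mu,\mu')=0$ for $k<a$. Moreover,*
$$\kappa_{\mathbb O}\cdot\dim\operatorname{gen}(c)^{\mu,\mu'}=p^{\dim\mathbb O}\,N_a(c;\mu,\mu').$$

*Proof.* **Step 1: graded modules.** Let $r=\operatorname{rank}G$, and let $\tilde I$ be the augmentation ideal of $\mathbb C[X][q^{\pm1}]$. The K-polynomial of a graded module $\mathcal F$ is $(1-q)^r\sigma_q(\mathcal F)$. It lies in $\tilde I^{\,j}$ if the support of $\mathcal F$ has codimension at least $j$ in $\mathfrak g^*$ [MS, §8.5].

The codimension of $\mathbb O$ is $r+2a$. Suppose $\mathcal F$ is supported on $\overline{\mathbb O}$ and has length $l$ at the generic point. It has a filtration whose quotients are $l$ shifts of $\Bbbk[\overline{\mathbb O}]$ and modules of smaller support. Order of vanishing is additive in products, so we may divide by $(1-q)^r$. Setting $q=1$ gives
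$$\sigma(\mathcal F)\in I^{2a},\qquad \sigma(\mathcal F)\equiv l\,\sigma(\Bbbk[\overline{\mathbb O}])\pmod{I^{2a+1}}.\tag{4.1}$$

**Step 2: the constant.** Identify $\mathfrak g$ with $\mathfrak g^*$, and put $\mathfrak v=\bigoplus_{\langle\alpha,\gamma\rangle\ge2}\mathfrak g_{-\alpha}$. The map $G\times^B\mathfrak v\to\overline{\mathbb O}$ is a flag variety bundle followed by the Jacobson–Morozov resolution [Ja3, §8]. Its derived direct image of $\mathcal O$ therefore has generic length one.

The Koszul complex of $G\times^B\mathfrak v$ in $T^*(G/B)$ has class $\sum_{S\subseteq\Psi}(-1)^{|S|}[\mathcal O(\sum_{\alpha\in S}\alpha)]$. By (3.3) and (4.1), $\tau_a(\sigma(\Bbbk[\overline{\mathbb O}]))=\kappa_{\mathbb O}$. Hence $\tau_a(\sigma(\mathcal F))=l\kappa_{\mathbb O}$.

**Step 3: bimodules.** Let $M$ be a bimodule supported on $\overline{\mathbb O}$. Its generic length over $Z_p$ is $\dim\operatorname{gen}(M)$.

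Since $\overline{\mathbb O}$ is a cone, $\operatorname{gr}M$ is also supported on it. Comparing leading coefficients of Hilbert polynomials shows that $\operatorname{gr}M$ has the same generic length over $\operatorname{gr}Z_p=S(\mathfrak g)^p$. The Frobenius map of $\mathbb O$ has degree $p^{\dim\mathbb O}$. Thus $\dim\operatorname{gen}(M)=p^{\dim\mathbb O}\,l$, where $l$ is the generic length of $\operatorname{gr}M$ over $S(\mathfrak g)$.

Apply this and Step 2, by linearity, to $c^{\mu,\mu'}$. ∎

## 5. Cells and distinguished elements

A simple object of $\mathsf{Bim}(C)$ is semisimple as a right $U_\chi$-module. Its right constituents are the duals $L^*$, with $L$ running through one $A$-orbit in $Y_\chi$. Let $o(w)$ be this orbit for $S_w$.

**Lemma 5.1.** *The left $\Bbbk$-cells are the fibres of $w\mapsto(\mathbb O_w,o(w))$. Moreover, $J_{\mathbb O}$ is the direct sum of the left cell modules attached to $\mathbb O$. The symmetric statements hold for right cells.*

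*Proof.* Left translation functors do not enlarge supports or create new right constituents. So $y\le_Lw$ implies $\mathbb O_y\subseteq\overline{\mathbb O}_w$, and if the two orbits are equal it implies $o(y)=o(w)$.

Conversely, suppose that $\mathbb O_y=\mathbb O_w$ and $o(y)=o(w)$. The space $E$ of right-module maps $S_w\to S_y$ is a nonzero rational $G_1C$-module. Evaluation $E\otimes S_w\to S_y$ is an equivariant bimodule map, where the left action on the source is diagonal. It is nonzero, hence surjective.

Every finite-dimensional representation of a closed subgroup scheme of $G$ is a subquotient of a finite-dimensional $G$-module. Choose such a module $V$ for $E$. Then $S_y$ is a composition factor of $V\otimes S_w$, and (K2) gives $y\le_Lw$. By symmetry, $w\le_Ly$. ∎

For an $A$-orbit $o\subseteq Y_\chi$ put $R_o=\prod_{L\in o}\operatorname{End}(L)$. These are the quotients of the fibre $\bar U|_\chi$ by its maximal $C$-stable ideals. They are thus exactly its simple quotients in $\mathsf{Bim}(C)$. In particular, every pair $(\mathbb O,o)$ occurs in Lemma 5.1. This defines the bijection of Theorem A.

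**Lemma 5.2.** *Let $a=a_{\mathbb O_w}$. Then $\operatorname{Ext}^k(IC_e,IC_w)=0$ for $k<a$. For $k=a$ this space is nonzero if and only if $S_w\cong R_{o(w)}$.*

*Proof.* Boundary orbits satisfy $a_{\mathbb O'}\ge a+1$. By (P), the local cohomology of $\mathcal L_w$ along $\partial\mathbb O_w$ vanishes in degrees $\le a+1$. Hence $H^k(\mathcal L_w)=0$ for $k<a$, and $H^a(\mathcal L_w)$ is the underived direct image of $S_w$ from $\mathbb O_w$.

Since $\mathcal L_e=\bar U$, the Ext groups vanish for $k<a$. For $k=a$, adjunction gives $\operatorname{Hom}_{\mathsf{Bim}(C)}(\bar U|_\chi,S_w)$. ∎

Proposition 4.1 will compute $\dim R_o=|o|(\dim L)^2$. The next section determines $|o|$.

## 6. Cell modules and the component group

Let $\mathfrak m\subset\mathsf Z$ be the augmentation ideal. Choose a maximal torus $T_0\subseteq C$ and put
$$\mathcal W=\pi_0\big(N_C(T_0)\big),\qquad\Lambda=\mathbb C[pX^*(T_0)].$$
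The finite group $\mathcal W$ surjects onto $A$, with kernel the Weyl group of $C^\circ$. Restricting Frobenius twists to $T_0$, as in (K3), makes $\Lambda$ a finite $\mathsf Z$-algebra. The localization $\Lambda_{\mathfrak m}$ is a local ring, because only the identity of a torus is conjugate to the identity.

Let $K$ be the Grothendieck group of finite-dimensional $U_\chi$-modules with generalized central character $\rho$ and a compatible $T_0$-action integrating that of $\operatorname{Lie}T_0$. Let $K'$ be the Grothendieck group of their duals, which are right modules.

**Lemma 6.1.** *The groups $K$ and $K'$ are free $\Lambda$-modules with bases indexed by $Y_\chi$. Restriction to $T_0$ gives a surjection*
$$J_{\mathbb O}\longrightarrow(K\otimes_\Lambda K')^{\mathcal W}$$
*whose kernel is killed by some $z_{\mathbb O}\in\mathsf Z\setminus\mathfrak m$.*

*Proof.* **Connected groups.** Let $H$ be $C^\circ$ or $T_0$. A simple object of $\mathsf{Bim}(H)$ is a direct sum of copies of one simple bimodule $Q=L\otimes L'^*$.

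The action of $H$ on $\operatorname{End}Q$ defines a central extension $\hat H=H\times_{PGL(Q)}GL(Q)$. The adjoint action of $\operatorname{Lie}H$ on $Q$ is restricted, so it embeds the Frobenius kernel $H_1$ in $\hat H$ as a normal subgroup. Put $\check H=\hat H/H_1$, a central extension of $H^{(1)}$ by $\mathbb G_m$. The functor $\operatorname{Hom}(Q,-)$ identifies the $Q$-isotypic objects of $\mathsf{Bim}(H)$ with the representations of $\check H$ of $\mathbb G_m$-weight $-1$.

The group $\check T_0$ is a maximal torus of the connected group $\check C^\circ$. By highest weight theory, restriction identifies $K(\mathsf{Bim}(C^\circ))$ with the Weyl group invariants in $K(\mathsf{Bim}(T_0))$.

Since $\chi$ is nilpotent and fixed by $T_0$, it vanishes on $\operatorname{Lie}T_0$. The same construction therefore applies to $T_0$ and $Q=L$. It shows that each $L$ has a $T_0$-structure, unique up to $pX^*(T_0)$. This proves freeness, and also $K(\mathsf{Bim}(T_0))=K\otimes_\Lambda K'$.

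**From $C^\circ$ to $C$.** Induction and restriction satisfy
$$\operatorname{Res}\operatorname{Ind}=\sum_{g\in A}g,\qquad\operatorname{Ind}\operatorname{Res}=\Bbbk[A]\otimes-.$$
The first identity gives surjectivity. The second shows that the class of $\Bbbk[A]$ kills the kernel.

Choose a $G$-module $V$ such that $\Bbbk[A]$ is a subquotient of $V^{(1)}|_C$, and put
$$z_{\mathbb O}=\prod_{\zeta\in\mathbb C,\ \zeta^{|A|}=1,\ \zeta\ne1}\ \sum_i(-\zeta)^{-i}\big[{\textstyle\bigwedge^i}V^{(1)}\big]\in\mathsf Z.\tag{6.1}$$
Its Brauer character is nonzero at $1$. It vanishes at every semisimple element of $C\setminus C^\circ$, since such an element has a nontrivial $|A|$-th root of unity as an eigenvalue.

Brauer characters separate classes of rational representations over $\overline{\mathbb F}_p$. So $z_{\mathbb O}\cdot[\Bbbk[A]]=|A|\,z_{\mathbb O}$ in the representation ring of $C^{(1)}$. This ring acts on $J_{\mathbb O}$, and hence $z_{\mathbb O}$ kills the kernel. ∎

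The image of this surjection contains $\sum_{L\in Y_\chi}[L]\otimes[L^*]$. Consequently, every relation among the functors in (K1) and (K3) that holds on $\mathbb H$ also holds on $K$ and on $K'$. Thus $K$ is a left $\mathbb H$-module, $K'$ is a right $\mathbb H$-module, and the surjection is a bimodule map.

For a representation $\pi$ of $A$, define the left $\mathbb H_{\mathfrak m}$-module
$$\mathcal M(\pi)=(K_{\mathfrak m}\otimes_{\mathbb C}\pi)^{\mathcal W}.$$
The fibre of $K'_{\mathfrak m}$ at the closed point of $\Lambda_{\mathfrak m}$ is $\mathbb CY_\chi$. Choose a $\mathcal W\times W$-equivariant linear section of the projection to this fibre. By Nakayama's lemma, it gives an isomorphism $K'_{\mathfrak m}\cong\Lambda_{\mathfrak m}\otimes\mathbb CY_\chi$. The same argument, using only $\mathcal W$, applies to the summand of $K'$ indexed by $Y_\Gamma$. Lemmas 5.1 and 6.1 now give
$$(J_{\mathbb O})_{\mathfrak m}\cong\mathcal M(\mathbb CY_\chi),\qquad (M_\Gamma)_{\mathfrak m}\cong\mathcal M(\mathbb CY_\Gamma).\tag{6.2}$$
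The first isomorphism also respects the right action of $W$.

Let $\epsilon_{\mathbb O}\in\mathbb CW$ be the sum of the central idempotents of the nonzero $E_{\mathbb O,\phi}$. Let $z$ be the product of the elements (6.1) over all nilpotent orbits.

**Proposition 6.2.**

1. *We have $z\epsilon_{\mathbb O}\in\mathbb H_{\overline{\mathbb O}}$.*
2. *If $\phi$ occurs in $\mathbb CY_\chi$, then $\mathcal M(\phi)_X\cong E_{\mathbb O,\phi}\neq0$.*
3. *The ideal $(\mathbb H_Z)_{\mathfrak m}$ of $\mathbb H_{\mathfrak m}$ is generated by the $\epsilon_{\mathbb O}$ with $\mathbb O\subseteq Z$.*

*Proof.* (1) Let $\mathbb O'\not\subseteq\overline{\mathbb O}$, and form $K'$ for $\mathbb O'$. Then $K'\epsilon_{\mathbb O}$ is a finitely generated projective module over the domain $\Lambda$. Its fibre at the identity vanishes by (S1) and (S2), so it is zero. By Lemma 6.1, $z_{\mathbb O'}\epsilon_{\mathbb O}$ kills $J_{\mathbb O'}$ on the right. These $J_{\mathbb O'}$ filter $\mathbb H/\mathbb H_{\overline{\mathbb O}}$, so $z\epsilon_{\mathbb O}$ kills that quotient.

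(2) By (S3), $E=E_{\mathbb O,\phi}$ is nonzero. Choose a primitive idempotent $\epsilon\in\mathbb CW$ with $\mathbb CW\epsilon\cong E$. By (S1) and (S2), $\mathbb CY_\chi\,\epsilon\cong\phi$ as an $A$-module. Part (1) and (6.2) give a surjection
$$\mathbb H_{\mathfrak m}\epsilon=(\mathbb H_{\overline{\mathbb O}})_{\mathfrak m}\,\epsilon\twoheadrightarrow(J_{\mathbb O})_{\mathfrak m}\,\epsilon\cong\mathcal M(\phi).\tag{6.3}$$
Hence $\mathcal M(\phi)_X$ is a quotient of the irreducible module $(\mathbb H\epsilon)_X=E$.

On the other hand, $\mathcal M(\phi)$ surjects onto $(\mathbb CY_\chi\otimes\phi)^A$. This is nonzero because $\mathbb CY_\chi$ is self-dual. Nakayama's lemma over the local ring $\mathbb C[X]_{\mathfrak m}$ gives $\mathcal M(\phi)_X\ne0$.

(3) By (6.2) and (6.3), $(J_{\mathbb O})_{\mathfrak m}$ is generated as a left module by vectors fixed by $\epsilon_{\mathbb O}$. Now use (1) and induction on $Z$. ∎

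## 7. Proof of Theorem A

Localizing at $\mathfrak m$ does not change $X$-coinvariants. So part 1 follows from (6.2) and Proposition 6.2(2).

**Lemma 7.1.** *The constant $\kappa_{\mathbb O}$ is nonzero.*

*Proof.* Suppose $\kappa_{\mathbb O}=0$, and put $a=a_{\mathbb O}$. By Proposition 4.1, $\tau_a\circ\sigma$ vanishes on $\mathbb H_{\overline{\mathbb O}}$.

Let $\epsilon\in\mathbb CW$ be the central idempotent of $E=E_{\mathbb O,1}$. For $x\in\widetilde W$ put $c=x^{-1}\epsilon x$. Then $zc\in\mathbb H_{\overline{\mathbb O}}$ by Proposition 6.2(1). By (3.3), $\sigma(zc)=z'\sigma(c)$, where $z'$ is obtained from $z$ by substituting $e^{-p\nu}$ for $t_\nu$. Since $z'\notin I$, we get $\sigma(c)\in I^{2a}$ and $\tau_a(\sigma(c))=0$.

With $\nu=x\rho$, this says
$$\sum_{u\in W}\operatorname{tr}(u,E)\,\big(2\|\nu\|^2-2(\nu,u\nu)\big)^a=0.$$
By Zariski density, this holds for every $\nu\in X_{\mathbb R}$.

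Now $\sum_u\operatorname{tr}(u,E)(\nu,u\nu)^k$ is a positive multiple of $\|\epsilon\,\nu^{\otimes k}\|^2$, and the tensors $\nu^{\otimes k}$ span $S^k(X_{\mathbb R})$. By (S4), this sum vanishes identically for $k<a$ and does not for $k=a$. The binomial expansion gives a contradiction. ∎

Proposition 4.1 now shows that $a(w)=a_{\mathbb O_w}$ for every $w$, because $\dim S_w\neq0$. By Lemma 5.2, $\Gamma$ contains exactly one distinguished element $d$, namely the one with $S_d=R_{Y_\Gamma}$. Its translate is
$$S_d^{\mu,\mu}=\bigoplus_{L\in Y_\Gamma}L^\mu\otimes(L^\mu)^*.$$
The modules $L^\mu$ in this sum are conjugate under $C$, so the sum has dimension $n_\Gamma(\dim L^\mu)^2$. Proposition 4.1 applied to $c_d$ gives the formula in part 2. ∎

## 8. Proof of Theorem B

Put $c_w^0=\sum_y(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,y$. For each fixed $w$ and all large $p$, the stalks of $IC_w$ have their characteristic-zero dimensions, so $c_w=c^0_w$. The bound depends on $w$, and cells can be infinite. We therefore need to reduce to a finite set of elements.

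We use these results of Lusztig [Lu1] about Kazhdan–Lusztig (KL) cells:

* There are finitely many left cells. Each contains exactly one Duflo involution $d$.
* The stalk of $IC_d(\mathbb Q)$ at the base point is nonzero in degree $-\mathbf a(d)$, where $\mathbf a$ is Lusztig's function.
* Distinct left cells in one two-sided cell are incomparable.
* Two-sided cells are in bijection with nilpotent orbits, in such a way that $\mathbf a$ corresponds to $a_{\mathbb O}$.

**Comparing the filtrations.** By Proposition 6.2(3), the ideal $\mathcal I_Z=(\mathbb H_Z)_{\mathfrak m}$ is independent of $p$. Moreover, $c_w\in\mathcal I_Z$ if and only if $\mathbb O_w\subseteq Z$. Indeed, for $z_1\in\mathsf Z\setminus\mathfrak m$, the generic fibre of $z_1c_w$ on $\mathbb O_w$ has nonzero virtual dimension.

So for each $w$, the orbit $\mathbb O_w$ takes a fixed value $\mathbb O^0_w$ for all large $p$. The span $\mathbb H^0_Z$ of the $c_w^0$ with $\mathbb O_w^0\subseteq Z$ is a two-sided ideal, because each product $xc_w^0x'$ involves only finitely many basis elements. Thus $\mathbb O_w^0$ is constant on two-sided KL cells.

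**A finite set.** The module $V$ in (6.1) can be chosen in characteristic zero and reduced modulo all large primes. So we may take $z$ independent of $p\gg0$.

Let $b_1,\dots,b_j$ generate $\mathbb H$ as a $\mathsf Z$-module. Choose a finite lower Bruhat set $F\subset\widetilde W$ containing all Duflo involutions and the supports of all the elements $zb_i\epsilon_{\mathbb O}b_{i'}$. Take $p$ so large that:

* the stalks of $IC_w$ have their characteristic-zero dimensions for all $w\in F$;
* elements of $F$ in the same left KL cell lie in the same left $\Bbbk$-cell.

Each condition involves only finitely many elements of $\widetilde W$.

By Proposition 6.2(1), each $zb_i\epsilon_{\mathbb O}b_{i'}$ is a combination of elements $c_w=c_w^0$ with $w\in F$ and $\mathbb O_w\subseteq\overline{\mathbb O}$. Hence $(\mathbb H_Z^0)_{\mathfrak m}=\mathcal I_Z$, and:

**(∗)** The $c_w$ with $w\in F$ and $\mathbb O_w=\mathbb O$ generate the nonzero $\mathsf Z_{\mathfrak m}$-module $\mathcal I_{\overline{\mathbb O}}/\mathcal I_{\partial\mathbb O}$.

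**Duflo involutions are distinguished.** By (∗), the map from two-sided KL cells to orbits is surjective. By Lusztig's count, it is bijective.

For a Duflo involution $d$, Lemma 5.2 gives $\mathbf a(d)\ge a_{\mathbb O_d}$. By Lusztig's bijection, the two sides have the same sum over all two-sided cells. So equality holds throughout, and $d$ is distinguished.

**Comparing the cell modules.** The module $\mathcal I_{\overline{\mathbb O}}/\mathcal I_{\partial\mathbb O}$ is a direct sum of localized left cell modules in two ways, one for KL cells and one for $\Bbbk$-cells. By (∗), each summand in either decomposition is generated by the $c_w$ with $w$ in the intersection of $F$ with the corresponding cell.

Every $(M_\Gamma)_{\mathfrak m}$ is nonzero, so every left $\Bbbk$-cell meets $F$. It therefore contains a Duflo involution, and by Theorem A it contains only one. So the distinguished elements are the Duflo involutions, and the two partitions of $F$ into left cells coincide.

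The two decompositions consequently have the same summands. Taking $X$-coinvariants finishes the proof. ∎

## 9. Characters for $\mathfrak{sl}_n$

Let $G=SL_n$ and $p>n$, the setting of [NZ]. Here $C=Z(G)C^\circ$, so every $n_\Gamma$ equals $1$.

We may assume that $\chi$ is regular nilpotent in a standard Levi subalgebra $\mathfrak l$, with Weyl group $W_{\mathfrak l}$. Take $T_0\subseteq T$ to be the connected centre of the Levi subgroup. Every simple $U_\chi$-module has a $T_0$-character, well defined up to a monomial factor.

**Theorem C.** *Let $L\in Y_\chi$ have distinguished element $d$, and put $a=a_{\mathbb O}$. The right $\Bbbk$-cell of $d$ contains elements $w$ with $N_a(c_w;\rho,0)\neq0$. Choose one for which $|N_a(c_w;\rho,0)|$ is smallest. Then for all $\mu\in D$, up to a monomial factor,*
$$\operatorname{ch}L^\mu=\frac{(-1)^a}{|W_{\mathfrak l}|}\cdot\frac{\prod_{\alpha>0}\big(1+e^{-\alpha}+\dots+e^{-(p-1)\alpha}\big)}{\prod_\beta(1-e^{p\beta})}\cdot\sum_y m_{y,w}\,\Sigma\big(\mu-y(0)\big).$$
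*Here all weights are restricted to $T_0$, and $\beta$ runs over the nonzero $T_0$-weights of $\operatorname{Lie}C$, with multiplicity.*

*Proof.* For a bimodule $M$ put
$$\sigma^{(p)}(M)=\sum_i(-1)^i\operatorname{ch}\operatorname{Tor}_i^{Z_p}(M,\Bbbk[\mathfrak t^{*(1)}]).$$
Passing to $\operatorname{gr}M$ and comparing Hilbert series gives
$$\sigma^{(p)}(M)=\sigma(M)\prod_{\alpha\in\Phi}\big(1+e^\alpha+\dots+e^{(p-1)\alpha}\big).\tag{9.1}$$

Suppose that $M$ is supported on $\overline{\mathbb O}$. We compute $\sigma^{(p)}(M)|_{T_0}$ by derived restriction in two steps, first to $\mathfrak l^{*(1)}$ and then to $\mathfrak t^{*(1)}$.

Near $\chi$, the intersection of $\mathbb O$ with $\mathfrak l^{*(1)}$ is the smooth fixed locus $\mathbb O^{T_0}$. It is open in the nilpotent cone $\mathcal N_{\mathfrak l}$, and its excess conormal bundle has weights $p\beta$. So the first restriction has $T_0$-graded generic length $\operatorname{ch}\operatorname{gen}(M)\prod_\beta(1-e^{p\beta})$ on $\mathcal N_{\mathfrak l}$.

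The second restriction multiplies generic length by the intersection number of $\mathcal N_{\mathfrak l}$ with $\mathfrak t^{*(1)}$, which is $|W_{\mathfrak l}|$. Smaller supports contribute zero, by Serre's vanishing theorem for intersection multiplicities. Hence
$$\sigma^{(p)}(M)|_{T_0}=|W_{\mathfrak l}|\;\operatorname{ch}\operatorname{gen}(M)\prod_\beta(1-e^{p\beta}).\tag{9.2}$$

There is exactly one simple $U_\chi$-module with central character $0$, and it is a baby Verma module [BMR, §5.2]. It equals $L'^{\,0}$ for a unique $L'\in Y_\chi$.

The reductive quotient of $C^\circ$ has simply connected derived group. So the extension $\check C^\circ$ in Lemma 6.1 has a character of $\mathbb G_m$-weight $-1$. Since also $C=Z(G)C^\circ$, the bimodule $L\otimes L'^*$ admits a $C$-structure.

By Lemma 5.1 and Proposition 4.1, the elements $w$ allowed in the theorem are those for which $S_w$ is a sum of copies of $L\otimes L'^*$. Such elements exist, and the minimal choice has exactly one copy. Thus $S_w^{\mu,0}=L^\mu\otimes(L'^{\,0})^*$.

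Apply (9.1), (9.2) and (3.3) to $c_w^{\mu,0}$. Then divide by $\operatorname{ch}(L'^{\,0})^*$, which is $\prod_{\alpha>0}(1+e^\alpha+\dots+e^{(p-1)\alpha})$ up to a monomial. This gives the stated formula. ∎

## References

* [AB] D. Arinkin, R. Bezrukavnikov, *Perverse coherent sheaves*, Mosc. Math. J. 10 (2010).
* [AJS] H. H. Andersen, J. C. Jantzen, W. Soergel, *Representations of quantum groups at a p-th root of unity and of semisimple groups in characteristic p: independence of p*, Astérisque 220 (1994).
* [BL] R. Bezrukavnikov, I. Losev, *Dimensions of modular irreducible representations of semisimple Lie algebras*, arXiv:2005.10030.
* [BM] R. Bezrukavnikov, I. Mirković, *Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution*, Ann. of Math. 178 (2013).
* [BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).
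* [BR] R. Bezrukavnikov, S. Riche, *On two modular geometric realizations of an affine Hecke algebra*, arXiv:2402.08281.
* [Hu] J. E. Humphreys, *Representations of reduced enveloping algebras and cells in the affine Weyl group*, arXiv:math/0502100.
* [Ja1] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.
* [Ja2] J. C. Jantzen, *Representations of Lie algebras in positive characteristic*, Adv. Stud. Pure Math. 40 (2004).
* [Ja3] J. C. Jantzen, *Nilpotent orbits in representation theory*, Progr. Math. 228 (2004).
* [Ka] S. Kato, *A homological study of Green polynomials*, Ann. Sci. Éc. Norm. Supér. 48 (2015).
* [Lo] I. Losev, *On modular Soergel bimodules, Harish-Chandra bimodules, and category O*, arXiv:2302.05782.
* [LO] I. Losev, V. Ostrik, *Classification of finite dimensional irreducible modules over W-algebras*, arXiv:1202.6097.
* [Lu1] G. Lusztig, *Cells in affine Weyl groups* I, Adv. Stud. Pure Math. 6 (1985); II, J. Algebra 109 (1987); IV, J. Fac. Sci. Univ. Tokyo 36 (1989).
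* [Lu2] G. Lusztig, *Character sheaves V*, Adv. Math. 61 (1986).
* [MS] E. Miller, B. Sturmfels, *Combinatorial Commutative Algebra*, Springer, 2005.
* [NZ] V. Nandakumar, G. Zhao, *Categorification via blocks of modular representations for $\mathfrak{sl}_n$*, arXiv, 2016.
* [Ri] S. Riche, *Geometric braid group action on derived categories of coherent sheaves*, Represent. Theory 12 (2008).
* [RW] S. Riche, G. Williamson, *Smith–Treumann theory and the linkage principle*, Publ. Math. IHÉS 136 (2022).
* [Sh] T. Shoji, *Geometry of orbits and Springer correspondence*, Astérisque 168 (1988).
* [Wi] G. Williamson, *Schubert calculus and torsion explosion*, J. Amer. Math. Soc. 30 (2017).
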